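\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,enumerate,algorithm,algpseudocode,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Multilevel Picard iterations for deterministic approximate\\ counting on graphs of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{\emph{AMS 2020 subject classification:} 68W25, 82B20}
\footnotetext{\emph{Key words and phrases:} hard-core model, hard spheres, graph colorings, derandomization, multilevel Picard iteration}}

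\begin{abstract}
We give a deterministic fully polynomial-time approximation scheme for the partition function of the hard-core model which needs no bound on the maximum degree $\Delta$. For every fixed $\delta>0$ it covers all activities up to $(1-\delta)\lambda_c(\Delta)$, where $\lambda_c(\Delta)$ is the tree uniqueness threshold. Its running time on $n$ vertices at relative accuracy $\eps$ is $(n/\eps)^{O_\delta(1)}$, in place of the bound $(n/\eps)^{O_\delta(\log\Delta)}$ for Weitz's algorithm. A multilevel decomposition of the Picard iteration for Weitz's recursion reduces the problem to polynomially many expectations over tree-indexed random walks, and these are evaluated by kernel regression on deterministically chosen samples. The method also yields deterministic polynomial-time approximation schemes for the hard-sphere gas and, in all degrees, for the number of proper colorings with $q\ge(3+\delta)\Delta+1$ colors.
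\end{abstract}

\section{Introduction and main results}

Partition functions are basic quantities in statistical physics, combinatorics, and statistical inference, and their approximation is a classical test of what randomness contributes to efficient computation. The standard example is the \emph{hard-core model}. For a graph $G$ on $\{1,\dots,n\}$ and activities $\lambda_1,\dots,\lambda_n\ge0$ its partition function is
\begin{equation}
Z(G)=\sum_{I\text{ independent in }G}\ \prod_{v\in I}\lambda_v .
\end{equation}
On graphs of maximum degree $\Delta\ge3$ the complexity of approximating $Z(G)$ is governed by the threshold
\begin{equation}
\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}}\sim\frac e\Delta .
\end{equation}
Above it there is no polynomial-time approximation scheme unless $\mathsf{NP}=\mathsf{RP}$ (see \cite{Sly,SlySun,GSV}).

For \emph{randomized} algorithms the range below the threshold is well understood. If the activity is at most $(1-\delta)\lambda_c(\Delta)$, then the Glauber dynamics mixes in polynomial time with an exponent that does not depend on $\Delta$ (see \cite{ALO,CLV}). Exact sampling in linear expected time is now available as well (see \cite{DaviesTan,Exact}).

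For \emph{deterministic} algorithms the reference point is still the correlation decay method of Weitz \cite{Weitz} from 2006. It explores a tree of branching number $\Delta-1$ to logarithmic depth and takes time $(n/\eps)^{O_\delta(\log\Delta)}$. This is only quasi-polynomial when the degree is unbounded, a well-known drawback (see, e.g., the introduction of \cite{CLV}). The degree also enters the exponent in polynomial interpolation (see \cite{Barvinok,PatelRegts,PetersRegts}), in the derandomization of Markov chains (see \cite{FGWWY}), and in the method based on coupling independence (see \cite{CFGZZ}). Large degrees can be handled if the connective constant is bounded (see \cite{SSSY,LiYang}) or if the parameters of the model lie in the uniqueness regime for all degrees at once (see \cite{LLY}). Neither condition covers the hard-core model on general graphs. We are not aware of an earlier deterministic polynomial-time scheme for all graphs at activity $c/\Delta$, however small the constant $c>0$.

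The same obstacle appears in two related problems. Discretizing the \emph{hard-sphere gas} produces graphs of polynomially large degree, and the deterministic algorithms in \cite{FGKKP,JMR} are quasi-polynomial. For \emph{proper $q$-colorings}, Jerrum's randomized algorithm \cite{Jerrum} works for $q>2\Delta$ in all degrees, whereas the deterministic algorithms in \cite{GamarnikKatz,LSS,CFGZZ} are polynomial for fixed $\Delta$.

Here we remove the degree from the exponent. For every fixed $\delta\in(0,1)$ we construct deterministic algorithms which approximate the following quantities to relative accuracy $\eps$:
\begin{enumerate}[(i)]
\item $Z(G)$, for every graph and all rational activities $\lambda_v\in[0,(1-\delta)\lambda_c(\Delta)]$, in time polynomial in the input length and $\eps^{-1}$ (Corollary~\ref{c:hardcore}, our main result);
\item the partition function of hard spheres of diameter one in a box of fixed dimension $d$, at any fixed rational activity below $e/\omega_d$, in time polynomial in the volume of the box and $\eps^{-1}$; here $\omega_d$ is the volume of the ball of radius one (Corollary~\ref{c:spheres});
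\item the number of proper $q$-colorings, for every graph and every $q\ge(3+\delta)\Delta+1$, in time polynomial in the input length and $\eps^{-1}$ (Corollary~\ref{c:colorings}).
\end{enumerate}
All three follow from one result on path-dependent fixed-point equations, Theorem~\ref{t:main}. The threshold in (i) is optimal by the hardness results above. No optimality is claimed in (ii) or (iii). The exponents are large and depend on the distance to the respective threshold, so the critical activity itself is not covered.

The starting point is the multilevel Picard iteration of E, Hutzenthaler, Jentzen, \& Kruse \cite{EHJK} for semilinear heat equations, which builds on \cite{Heinrich,Giles}. They write the $k$-th Picard iterate as a sum of increments and observe that the $l$-th increment, being of order $\rho^{-l}$, is needed only to relative accuracy $\rho^{-(k-l)}$. They use this to save Monte Carlo samples. We use it to keep the polynomial degree of the $k$-th approximation linear in $k$. The Monte Carlo averages are then replaced by a deterministic regression procedure.

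Several further ingredients are borrowed. Grading a nonlinear iteration by an auxiliary variable is as in Adomian \cite{Adomian}, and truncation by Cauchy's estimate is as in Barvinok \cite{Barvinok}. Davies \& Tan \cite{DaviesTan} correct a coarse local approximation of the tree recursion, at random and in bounded degree. Our subsampling is the greedy form of Maurey's lemma \cite{Pisier} (cf.\ kernel herding \cite{Herding}). Backward regression along samples is familiar from \cite{LS}, and least squares with a sampled covariance matrix from, e.g., \cite{KriegUllrich}.

\subsection{Notation}
We write $\|\cdot\|$ for the supremum norm of a function and for the associated operator norm. On finite-dimensional real spaces $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are the Euclidean inner product and norm, so that $|\cdot|$ is the Frobenius norm on matrices. For a finitely supported probability measure $\nu$ we put $\|v\|_\nu^2=\sum_h\nu(h)|v(h)|^2$. Adjacency in $G$ is written $v\sim w$. Empty products equal one. Running times count bit operations.

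\section{Multilevel Picard iteration for counting recursions}

\subsection{A fixed-point equation for the hard-core model}\label{s:fixed}

For an induced subgraph $H$ of $G$ and a vertex $v$ of $H$ let $\ell_H(v)=\log(Z(H)/Z(H-v))$. For a neighbor $w$ of $v$ in $H$ let $H_{v,w}$ arise from $H$ by deleting $v$ and all neighbors $w'<w$ of $v$. Split $Z(H)$ according to whether $v$ is occupied, and remove the neighbors of $v$ one by one. This gives Weitz's recursion in the form
\begin{equation}\label{e:weitz}
\ell_H(v)=\log\Big(1+\lambda_v\exp\Big(-\sum_{w\in H,\ w\sim v}\ell_{H_{v,w}}(w)\Big)\Big).
\end{equation}
A vertex is still present after several steps of \eqref{e:weitz} exactly if none of these steps has deleted it. The dependence on the past is thus a product of pairwise factors, and we now isolate this structure.

Let $\cA$ be a finite set of \emph{types} with a distinguished root type $o$. Let $P\colon\cA^2\to[0,1]\cap\Q$ have row sums at most one, and let $K\colon\cA^2\to\{0,1\}$. For a nonempty word $h=a_0\cdots a_l$ put $a_h=a_l$ and $K_h(b)=\prod_{i=0}^lK(a_i,b)$. We call $hb$ a \emph{child} of $h$ if $P(a_h,b)K_h(b)>0$. The set $\cH$ of \emph{histories} consists of the word $o$ and its descendants. For functions $v$ on $\cH$ define
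\begin{equation}
(\E v)(h)=\sum_{b\colon hb\in\cH}P(a_h,b)\,v(hb).
\end{equation}
Then $\|\E v\|\le\|v\|$. We identify a function $g$ on $\cA$ with $h\mapsto g(a_h)$. For a family $f=(f_a)_{a\in\cA}$ of scalar functions we write $f(v)$ for $h\mapsto f_{a_h}(v(h))$. The equations that we solve are of the form
\begin{equation}\label{e:fixed}
u^\infty=f(\E u^\infty).
\end{equation}

To cast \eqref{e:weitz} in this form, fix a vertex $i$. The types are $o$ and the ordered edges $(v,w)$. The type $o$ has \emph{head} $i$ and deletes $\{1,\dots,i-1\}$. The type $(v,w)$ has head $w$ and deletes $\{v\}\cup\{w'\sim v\colon w'<w\}$. Put $P(a,(v,w))=1/\Delta$ if $a$ has head $v$, and let all other entries of $P$ vanish. Put $K(a,b)=0$ exactly if $a$ deletes the head of $b$.

Let $H(h)$ be the graph left after all deletions in $h\in\cH$. It contains the head $v$ of $a_h$, and the children of $h$ correspond to the neighbors of $v$ in $H(h)$. Hence \eqref{e:fixed} holds with
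\begin{equation}\label{e:hc}
u^\infty(h)=\Delta\,\ell_{H(h)}(v),\qquad f_{a_h}(y)=\Delta\log(1+\lambda_ve^{-y}).
\end{equation}
Summing $u^\infty(o)/\Delta$ over the $n$ choices of $i$ gives $\log Z(G)$.

\subsection{The approximation scheme}\label{s:scheme}

A \emph{monomial} is an expression defined recursively by
\begin{equation}\label{e:monomial}
M=g\prod_{i=1}^t\E M_i ,
\end{equation}
where $t\in\N_0$, $g\colon\cA\to[-1,1]\cap\Q$, and $M_1,\dots,M_t$ are monomials. It is stored as a rooted tree with a function on $\cA$ at each node, and it defines a function $M\colon\cH\to[-1,1]$. Its \emph{size} is the number of edges of the tree. A \emph{tree polynomial} is a sum of monomials, with repetitions allowed. Its \emph{length} is the number of summands, and its size is their largest size.

If $c\colon\cA\to\Q$ and $v_1,\dots,v_t$ are tree polynomials, then so is $c\prod_i\E v_i$. Indeed, we split $c$ into $1+\lfloor\|c\|\rfloor$ equal parts and multiply out. The result has
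\begin{equation}\label{e:rules}
\text{size}\le\sum_{i=1}^t\big(1+\operatorname{size}(v_i)\big),\qquad
\text{length}=\big(1+\lfloor\|c\|\rfloor\big)\prod_{i=1}^t\operatorname{length}(v_i).
\end{equation}

Replacing $f$ by polynomials and performing $k$ ordinary Picard steps gives a tree polynomial, but its size is in general exponential in $k$ and its length doubly exponential. We therefore organize the iteration in levels. Let $D_0$ be a tree polynomial which approximates $u^\infty$ to a small fixed accuracy. Write
\begin{equation}\label{e:levels}
f=\sum_{j=0}^\infty f^{[j]},\qquad f^{[j]}_a(y)=\sum_{t=0}^{A(j+1)}c_{j,t}(a)\,y^t ,
\end{equation}
where the polynomials $f^{[j]}$ decay geometrically in $j$. For $k,l\in\N_0$ define
\begin{equation}\label{e:scheme}
\begin{split}
D_{l+1}&=-\1_{\{l=0\}}D_0+\sum_{j=0}^{l}\sum_{t=0}^{A(j+1)}c_{j,t}
\sum_{\substack{i_1,\dots,i_t\in\N_0\\ i_1+\dots+i_t=l-j}}(\E D_{i_1})\cdots(\E D_{i_t}),\\
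U_k&=D_0+D_1+\dots+D_k .
\end{split}
\end{equation}
If $f=f^{[0]}$ is affine, then $D_1,D_2,\dots$ are exactly the increments of the Picard iteration started at $D_0$. In general, an increment of level $l$ is multiplied in $U_k$ only by factors whose levels add up to less than $k-l$. As in \cite{EHJK}, each new level depends on all earlier ones. The algorithm lists the monomials of $U_k$ and evaluates each of them at $o$ by the procedure in Subsection~\ref{s:code}.

\section{Convergence and complexity of the multilevel Picard iteration}

\subsection{Setting}\label{s:setting}

Let $B\ge2$ be an integer, let $\cA,o,P,K,\cH,\E$ be as in the general part of Subsection~\ref{s:fixed}, and let $N=|\cA|$. For every $a\in\cA$ let $J_a\subseteq[-B,B]$ be a closed interval with rational endpoints and length at least $2/B$, and let $\pi_a\colon\R\to J_a$ be the nearest-point projection. Let $f_a$ be holomorphic and bounded in modulus by $B$ on $\{y\in\mathbb C\colon\dist(y,J_a)<1/B\}$, and real on $J_a$. For bounded $v\colon\cH\to\R$ put $\Phi(v)=f(\pi(\E v))$. Assume that
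\begin{equation}\label{e:contraction}
\|\Phi^B(v)-\Phi^B(v')\|\le\tfrac12\|v-v'\|
\end{equation}
for all bounded $v,v'\colon\cH\to\R$, where $\Phi^B$ is the $B$-fold iterate. Let $u^\infty$ be a fixed point of $\Phi$, and assume that
\begin{equation}\label{e:margin}
(\E u^\infty)(h)+[-1/B,1/B]\subseteq J_{a_h}\qquad\text{for all }h\in\cH .
\end{equation}

The input consists of the tables $P$, $K$, and $(J_a)_{a\in\cA}$, of total bit length $S\ge\max\{N,2\}$. The functions $f_a$ are accessed through an oracle which, given $a$, a rational $y\in J_a$, and $t\in\N$, returns a multiple of $2^{-t}$ within $2^{-t}$ of $f_a(y)$. Unless stated otherwise, a \emph{constant} is a number which depends only on $B$. Cauchy's estimate gives $|f_a'|\le B^2$ on $J_a$, so $\Phi$ is $B^2$-Lipschitz.

\subsection{Pseudocode}\label{s:code}

Let $\gamma$ be the reciprocal of a positive integer and let $m=\gamma^{-2}$. The following procedure takes a monomial $M$ as in \eqref{e:monomial} and a finitely supported rational probability measure $\nu$ on $\cH$. It returns approximate values of $M$ on the support of $\nu$. The kernel $\kappa_M$ is defined in Lemma~\ref{l:features}.

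\begin{algorithm}[H]
\caption{Deterministic evaluation of a monomial}
\begin{algorithmic}[1]
\Function{Eval}{$M,\nu$}
\State Select $h_1,\dots,h_m$ from the support of $\nu$ by Lemma~\ref{l:subsample}, using $\kappa_M$;
\State $\nu'\gets\frac1m\sum_{r=1}^m\delta_{h_r}$;
\State $\nu''(hb)\gets\nu'(h)P(a_h,b)$ for all children $hb$ of histories $h$ with $\nu'(h)>0$;
\If{$\nu''\neq0$}
\State Normalize $\nu''$ and set $\widetilde M_i\gets\textsc{Eval}(M_i,\nu'')$ for $i=1,\dots,t$;
\EndIf
\State $y_r\gets g(a_{h_r})\prod_{i=1}^t(\E\widetilde M_i)(h_r)$ for $r=1,\dots,m$; \Comment{Empty sums are zero}
\State $\alpha\gets\big[(\kappa_M(h_r,h_{r'}))_{r,r'}+\gamma m\,\mathrm{Id}\big]^{-1}y$;
\State \Return $h\mapsto\sum_r\alpha_r\kappa_M(h_r,h)$, rounded to the nearest point of $\gamma\mathbb Z\cap[-1,1]$;
\EndFunction
\end{algorithmic}
\end{algorithm}

\subsection{Sketch of the proof}

The error has two sources. The truncation error $\|U_k-u^\infty\|$ decays geometrically, because the $D_l$ are Taylor coefficients of Picard iterates with a complex parameter, and these iterates stay bounded on a disc of radius greater than one (Theorem~\ref{t:rate}). Since $U_k$ has size $O(k)$ and length $2^{O(k)}$ (Lemma~\ref{l:cost}), polynomially many monomials suffice.

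For the evaluation error we write $M(h)=\langle w,\psi(h)\rangle$ in a space of very large dimension. The vector $w$ contains all interactions among future steps and is never computed. The vector $\psi(h)$ contains only the interactions between the past and the future, so inner products of such vectors factorize over the tree (Lemma~\ref{l:features}). These inner products suffice to reduce any population of histories to $m$ members and to recover the values on the discarded ones (Lemmas~\ref{l:subsample} and~\ref{l:eval}). The population therefore does not grow with the depth.

\subsection{Preliminary results for polynomial approximations}

\begin{lemma}[Levels of the nonlinearity]\label{l:levels}
In the setting of Subsection~\ref{s:setting} there is a constant $r_0\in(0,1/(2B)]$ with the following property. For every $\eta\in(0,1)$ there are $A=A(B,\eta)\in\N$ and rational polynomials $f^{[j]}_a$ of the form \eqref{e:levels} such that
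\begin{enumerate}[(i)]
\item if $y\in\mathbb C$ and $\dist(y,J_a)\le r_0$, then $\sum_{j\ge0}f_a^{[j]}(y)=f_a(y)$ and $|f_a^{[j]}(y)|\le\eta4^{-j}$ for all $j\ge1$,
\item $\sum_{t=0}^{A(j+1)}(1+\lfloor\|c_{j,t}\|\rfloor)\le A^{j+1}$ for all $j\ge0$, and
\item the coefficients of $f^{[j]}$ can be computed in time $(2^jS)^A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=x(y)$ map $J_a$ affinely onto $[-1,1]$. In this variable $f_a$ is holomorphic within distance $B^{-2}$ of $[-1,1]$. This region contains the Bernstein ellipse with parameter $\varrho=1+1/(2B^2)$. By \cite[Theorem~8.1]{Trefethen}, the coefficient of the Chebyshev polynomial $T_t$ in the expansion of a function bounded by $B$ in this ellipse has modulus at most $2B\varrho^{-t}$. Inside the ellipse with parameter $\sqrt\varrho$ we have $|T_t|\le\varrho^{t/2}$. As $J_a$ has length at least $2/B$, there is a constant $r_0\le1/(2B)$ such that $x(y)$ lies in this smaller ellipse whenever $\dist(y,J_a)\le r_0$.

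Let $Q_{a,p}$ be the Chebyshev series truncated at degree $p\ge1$, with each coefficient replaced by a dyadic approximation of accuracy $\varrho^{-p}/(p+1)$. For a constant $C$ we obtain
\[
|Q_{a,p}(y)-f_a(y)|\le\varrho^{-p/2}+\sum_{t>p}2B\varrho^{-t/2}\le C\varrho^{-p/2}
\qquad\text{if }\dist(y,J_a)\le r_0 .
\]
The Chebyshev coefficients are cosine coefficients of a function with Lipschitz constant at most $B^3$. Riemann sums with $2^{O(p)}$ nodes therefore provide the approximations. The moduli of the coefficients of $T_t$ sum to at most $3^t$, and those of $x(y)$ to at most $2B^2$. Hence the coefficients of $Q_{a,p}$ in the variable $y$ are bounded by $2^{O(p)}$, uniformly in $a$.

Choose $p_0$ such that $C\varrho^{-p_0(j+1)/2}\le\eta4^{-j}/8$ for all $j\ge0$. Set $f_a^{[0]}=Q_{a,p_0}$ and $f_a^{[j]}=Q_{a,p_0(j+1)}-Q_{a,p_0j}$ for $j\ge1$. Then (i) holds, and (ii) and (iii) hold for sufficiently large $A$.
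\end{proof}

\begin{lemma}[The coarsest level]\label{l:coarse}
In the setting of Subsection~\ref{s:setting} let $\eta\in(0,1)$. There is a tree polynomial $D_0$ with $\|D_0-u^\infty\|\le\eta$ whose size and length are bounded in terms of $B$ and $\eta$. For fixed $B$ and $\eta$ it can be computed in time polynomial in $S$.
\end{lemma}

\begin{proof}
Choose a multiple $k$ of $B$ with $B2^{-k/B}\le\eta/2$. Since $\|u^\infty\|\le B$, assumption \eqref{e:contraction} gives $\|\Phi^k(0)-u^\infty\|\le\eta/2$.

Let $\xi=\eta/(2kB^{2k})$. The functions $f_a\circ\pi_a$ are $B^2$-Lipschitz with values in $[-B,B]$. Let $Q_a$ be their Bernstein polynomials on $[-B,B]$ of degree $p=\lceil(2B^3/\xi)^2\rceil$, formed from dyadic sample values in $[-B,B]$ of accuracy $\xi/2$. On $[-B,B]$ we then have $|Q_a|\le B$ and $|Q_a-f_a\circ\pi_a|\le B^3/\sqrt p+\xi/2\le\xi$. The coefficients of $Q_a$ are bounded in terms of $B$ and $p$.

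Let $D_0$ be the $k$-th iterate of $v\mapsto Q(\E v)$ started at $0$. The Lipschitz property of $\Phi$ yields $\|D_0-\Phi^k(0)\|\le\xi\sum_{i<k}B^{2i}\le\eta/2$. The remaining claims follow from $k$ applications of \eqref{e:rules}.
\end{proof}

\subsection{Preliminary results for the evaluation of monomials}

\begin{lemma}[Separation of past and future]\label{l:features}
In the setting of Subsection~\ref{s:setting} let $M$ be a monomial. There are vectors $w$ and $\psi(h)$, $h\in\cH$, in a Euclidean space such that
\begin{equation}
M(h)=\langle w,\psi(h)\rangle,\qquad|\psi(h)|\le1,\qquad|w|^2\le N .
\end{equation}
Moreover, $\kappa_M(h,h')=\langle\psi(h),\psi(h')\rangle$ is rational and can be computed in time polynomial in $S$, the size of $M$, and the lengths of $h$ and $h'$.
\end{lemma}

\begin{proof}
Let the tree of $M$ have nodes $0,\dots,k$, root $0$, and functions $g_0,\dots,g_k$. Write $j^-$ for the parent of $j$, and $i\prec j$ if $i$ is a proper ancestor of $j$. For $b=(b_0,\dots,b_k)\in\cA^{k+1}$ define
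\begin{equation}
\begin{split}
\psi(h)_b&=\1_{\{b_0=a_h\}}\prod_{j=1}^k\sqrt{P(b_{j^-},b_j)}\,K_h(b_j),\\
w_b&=g_0(b_0)\prod_{j=1}^k\Big[\sqrt{P(b_{j^-},b_j)}\,g_j(b_j)\prod_{i\prec j,\ i\ne0}K(b_i,b_j)\Big].
\end{split}
\end{equation}
Unfolding \eqref{e:monomial} shows that $M(h)=\sum_bw_b\psi(h)_b$. For fixed $b_0$ the sum of $\prod_jP(b_{j^-},b_j)$ over $b_1,\dots,b_k$ is at most one. This proves both norm bounds.

If $a_h\ne a_{h'}$, then $\kappa_M(h,h')=0$. Otherwise $\kappa_M(h,h')=F_0(a_h)$, where the functions $F_i$ on $\cA$ are obtained from the leaves upwards by
\[
F_i(a)=\prod_{j\colon j^-=i}\ \sum_{b\in\cA}P(a,b)K_h(b)K_{h'}(b)F_j(b).
\]
All these numbers lie in $[0,1]$, and their denominators divide the $k$-th power of a common denominator of $P$. The computation thus takes polynomial time.
\end{proof}

\begin{lemma}[Subsampling]\label{l:subsample}
Let $\psi$ be as in Lemma~\ref{l:features}, let $\nu$ be a finitely supported rational probability measure on $\cH$, and let $m=\gamma^{-2}\in\N$. Given the values of $\kappa_M$ on the support of $\nu$, one can find $h_1,\dots,h_m$ in this support, in time polynomial in $m$ and the length of these data, such that $\nu'=\frac1m\sum_r\delta_{h_r}$ satisfies
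\begin{equation}\label{e:subsample}
\|\langle x,\psi\rangle\|_\nu^2\le\|\langle x,\psi\rangle\|_{\nu'}^2+\gamma|x|^2\qquad\text{for all vectors }x .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_h\nu(h)\psi(h)\psi(h)^{\top}$ and $X(h)=\psi(h)\psi(h)^\top-\Sigma$. Under $\nu$ the matrix $X$ has mean zero and $|X|^2$ has mean at most one. For every matrix $Y$ the mean of $|Y+X|^2$ is therefore at most $|Y|^2+1$.

Choose $h_r$ successively so as to minimize $|X(h_1)+\dots+X(h_r)|^2$. This quantity can be computed exactly, because $\langle\psi(h)\psi(h)^\top,\psi(h')\psi(h')^\top\rangle=\kappa_M(h,h')^2$. By induction it is at most $r$. Hence $|\frac1m\sum_rX(h_r)|\le m^{-1/2}=\gamma$. The Frobenius norm dominates the spectral norm, and \eqref{e:subsample} follows.
\end{proof}

\subsection{Error analysis for the approximation scheme}

\begin{lemma}[Evaluation error]\label{l:eval}
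In the setting of Subsection~\ref{s:setting} let $M$ be a monomial of size $k$ and let $\widetilde M=\textsc{Eval}(M,\nu)$. Then
\begin{equation}\label{e:eval}
\|\widetilde M-M\|_\nu\le2(k+1)\sqrt{\gamma N}.
\end{equation}
For $\nu=\delta_o$ the running time is polynomial in $S$, $\gamma^{-1}$, and the bit length of $M$.
\end{lemma}

\begin{proof}
Let $w$ and $\psi$ be as in Lemma~\ref{l:features}, and let $\mathcal E=(\frac1m\sum_r|y_r-M(h_r)|^2)^{1/2}$. The vector $\hat w=\sum_r\alpha_r\psi(h_r)$ is the minimizer of the quadratic function
\[
\mathcal J(x)=\frac1m\sum_{r=1}^m|\langle x,\psi(h_r)\rangle-y_r|^2+\gamma|x|^2 ,
\]
since the equation defining $\alpha$ makes the gradient vanish at $\hat w$. By \eqref{e:subsample} and the expansion of $\mathcal J$ at its minimizer,
\begin{equation}
\|\langle w-\hat w,\psi\rangle\|_\nu^2
\le\|\langle w-\hat w,\psi\rangle\|_{\nu'}^2+\gamma|w-\hat w|^2
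=\mathcal J(w)-\mathcal J(\hat w)\le\mathcal E^2+\gamma N .
\end{equation}
The output is $\langle\hat w,\psi\rangle$ after rounding. As $|M|\le1$, rounding adds at most $\gamma\le\sqrt{\gamma N}$ to the error. Thus
\begin{equation}\label{e:onestep}
\|\widetilde M-M\|_\nu\le\mathcal E+2\sqrt{\gamma N}.
\end{equation}
If $t=0$ or $\nu''=0$, then $\mathcal E=0$. Otherwise we use that all factors in $y_r$ and in \eqref{e:monomial} lie in $[-1,1]$, that $|\E v|^2\le\E(|v|^2)$, and that $\nu''$ has mass at most one before normalization. This gives
\[
\mathcal E\le\sum_{i=1}^t\|\E(\widetilde M_i-M_i)\|_{\nu'}\le\sum_{i=1}^t\|\widetilde M_i-M_i\|_{\nu''}.
\]
By induction over the tree, each of its $k+1$ nodes contributes at most $2\sqrt{\gamma N}$ through \eqref{e:onestep}. This proves \eqref{e:eval}.

Now let $\nu=\delta_o$. There is at most one call for each node. Every call receives at most $mN$ histories of length at most $k+1$. Their weights are formed from multiples of $1/m$ and entries of $P$ by a single normalization, and all returned values lie in $\gamma\mathbb Z\cap[-1,1]$. Bit lengths hence do not accumulate between calls. Each call takes polynomial time by Lemma~\ref{l:features}, Lemma~\ref{l:subsample}, and exact solution of a positive definite rational linear system.
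\end{proof}

\begin{theorem}\label{t:rate}
In the setting of Subsection~\ref{s:setting} let $R=2^{1/(3B)}$. There is a constant $\eta\in(0,1)$ such that the scheme \eqref{e:scheme}, with $f^{[j]}$ and $D_0$ taken from Lemmas~\ref{l:levels} and~\ref{l:coarse} for this $\eta$, satisfies
\begin{equation}
\|D_k\|\le R^{-k}\qquad\text{and}\qquad\|U_k-u^\infty\|\le\frac{R^{1-k}}{R-1}\qquad\text{for all }k\in\N .
\end{equation}
\end{theorem}

\begin{proof}
We begin with the \emph{stability of the fixed point under complex perturbations}. Let $Lv=f'(\E u^\infty)\,\E v$, so that $\|L\|\le B^2$. By \eqref{e:margin} we have $u^\infty=f(\E u^\infty)$. Cauchy's estimates show for complex-valued $v$ with $\|v\|\le1/(2B)$ that
\begin{equation}\label{e:taylor}
\|f(\E(u^\infty+v))-u^\infty-Lv\|\le\sum_{t\ge2}B(B\|v\|)^t\le2B^3\|v\|^2 .
\end{equation}
For real $v$ in this range the projections in $\Phi(u^\infty+v)$ are inactive by \eqref{e:margin}. So $L^B$ is the derivative of $\Phi^B$ at $u^\infty$, and \eqref{e:contraction} gives $\|L^B\|\le1/2$. The norm of $L^B$ is the supremum of its absolute row sums, so this bound holds on complex-valued functions too.

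Put $\|v\|_*=\max_{0\le i<B}R^{3i}\|L^iv\|$ and $\Gamma=2B^{2B}$. Since $R^{3B}=2$, we have
\[
\|v\|\le\|v\|_*\le\Gamma\|v\|\qquad\text{and}\qquad\|Lv\|_*\le R^{-3}\|v\|_* .
\]
Choose a constant $s\in(0,r_0]$ with $R^{-3}+2\Gamma B^3s\le R^{-2}$, and let $\mathcal B$ be the set of $v\colon\cH\to\mathbb C$ with $\|v-u^\infty\|_*\le s$. By \eqref{e:taylor},
\begin{equation}\label{e:local}
\|f(\E v)-u^\infty\|_*\le R^{-2}\|v-u^\infty\|_*\qquad\text{for all }v\in\mathcal B .
\end{equation}
We take $\eta=(1-R^{-1})s/(6\Gamma)$. In particular $D_0\in\mathcal B$.

Next we introduce the \emph{Picard iteration with a parameter}. For $z\in\mathbb C$ with $|z|\le R$ and $v\in\mathcal B$ let
\begin{equation}\label{e:psi}
\Psi_z(v)=(1-z)D_0+z\sum_{j\ge0}z^jf^{[j]}(\E v).
\end{equation}
The series converges uniformly by Lemma~\ref{l:levels}(i), because $s\le r_0$ and $R\le2$. The same lemma yields
\[
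\Psi_z(v)-u^\infty=(1-z)(D_0-u^\infty)+z\big(f(\E v)-u^\infty\big)+z\sum_{j\ge1}(z^j-1)f^{[j]}(\E v).
\]
Together with \eqref{e:local} this shows that
\[
\|\Psi_z(v)-u^\infty\|_*\le3\Gamma\eta+R^{-1}s+2\Gamma\eta\sum_{j\ge1}(2^j+1)4^{-j}\le R^{-1}s+6\Gamma\eta=s .
\]
Consequently the iterates $W_0(z)=D_0$ and $W_{k+1}(z)=\Psi_z(W_k(z))$ remain in $\mathcal B$. By induction, each coordinate of $W_k$ is holomorphic for $|z|<R$.

Finally we \emph{identify the levels}. By \eqref{e:psi}, the constant coefficient of $W_{k+1}$ is $D_0$, and its coefficient of $z^{l+1}$ arises from the coefficients of $z^0,\dots,z^l$ in $W_k$ by the rule \eqref{e:scheme}. Induction on $k$ shows that the coefficient of $z^l$ in $W_k$ equals $D_l$ for all $l\le k$. Since $\|W_k(z)-u^\infty\|\le s\le1$, Cauchy's estimate bounds the norm of the coefficient of $z^l$ in $W_k$ by $R^{-l}$ for every $l\ge1$. Hence
\[
\|D_k\|\le R^{-k}\qquad\text{and}\qquad\|W_k(1)-U_k\|\le\frac{R^{-k}}{R-1}.
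\]
Moreover $\Psi_1(v)=f(\E v)$, so \eqref{e:local} gives $\|W_k(1)-u^\infty\|\le R^{-2k}$. The triangle inequality concludes the proof.
\end{proof}

\subsection{Analysis of the running time and consequences for counting}

\begin{lemma}[Size and length of the approximations]\label{l:cost}
In the situation of Theorem~\ref{t:rate} there is a constant $C$ such that, for all $k\in\N$, the tree polynomial $U_k$ has size at most $Ck$ and length at most $C^k$, and can be written down in time $(2^kS)^C$.
\end{lemma}

\begin{proof}
Let $\sigma_l$ and $\Lambda_l$ be the size and the length of $D_l$. Lemma~\ref{l:coarse} bounds $\sigma_0$ and $\Lambda_0\ge1$ by constants.

We claim that $\sigma_l\le\sigma_0+A(1+\sigma_0)l$. If this holds up to $l$, then by \eqref{e:rules} a product with index $j$ in \eqref{e:scheme} has size at most
\[
A(j+1)(1+\sigma_0)+A(1+\sigma_0)(l-j)=A(1+\sigma_0)(l+1).
\]
The term $-D_0$ has size $\sigma_0$, so the claim holds for $l+1$.

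Let $X=A(2\Lambda_0)^A$ and $z=1/(4X)$. We claim that $\sum_{l\le k}\Lambda_lz^l\le2\Lambda_0$ for all $k\in\N_0$. If this holds for $k$, then \eqref{e:rules}, \eqref{e:scheme}, and Lemma~\ref{l:levels}(ii) give
\[
\sum_{l\le k+1}\Lambda_lz^l\le\Lambda_0+z\Lambda_0+z\sum_{j\ge0}z^jA^{j+1}(2\Lambda_0)^{A(j+1)}
=(1+z)\Lambda_0+\tfrac13\le2\Lambda_0 .
\]
Thus $\Lambda_l\le2\Lambda_0(4X)^l$.

Every index tuple in \eqref{e:scheme} contributes at least one monomial. The function at a node is, up to sign, a function occurring in $D_0$ or some $c_{j,t}/(1+\lfloor\|c_{j,t}\|\rfloor)$ with $j<k$. The time bound now follows from Lemma~\ref{l:levels}(iii) and Lemma~\ref{l:coarse}.
\end{proof}

\begin{theorem}\label{t:main}
For every integer $B\ge2$ there are $C<\infty$ and a deterministic algorithm which, for every instance of the setting in Subsection~\ref{s:setting} and every $\eps\in(0,1)$, computes $u^\infty(o)$ to absolute accuracy $\eps$ in time $(S/\eps)^C$.
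\end{theorem}

\begin{proof}
By Theorem~\ref{t:rate} some $k=O(\log(2/\eps))$ satisfies $\|U_k-u^\infty\|\le\eps/2$. Lemma~\ref{l:cost} lists the $\Lambda\le(2/\eps)^{O(1)}$ monomials of $U_k$ in time $(S/\eps)^{O(1)}$. Let $\sigma=O(k)$ bound their sizes, and take $\gamma^{-1}=\lceil16N(\sigma+1)^2\Lambda^2\eps^{-2}\rceil$. Lemma~\ref{l:eval} with $\nu=\delta_o$ evaluates each monomial at $o$ to accuracy $\eps/(2\Lambda)$ in time $(S/\eps)^{O(1)}$. We return the sum of these values.
\end{proof}

It remains to check in each application that $B$ can be chosen independently of the degree. The functions $f_a$ below are built from exponentials and logarithms away from their singularities, so the oracle can be implemented in polynomial time. We first treat the hard-core model. The contraction estimate in the proof is the familiar one for the potential function of \cite{LLY,SSSY}; we include it to exhibit its uniformity in $\Delta$.

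\begin{corollary}[Hard-core model]\label{c:hardcore}
For every $\delta\in(0,1)$ there are $C=C(\delta)$ and a deterministic algorithm with the following property. Let $G$ be a graph, let $\Delta$ be the larger of $3$ and its maximum degree, and let $\lambda_v\in[0,(1-\delta)\lambda_c(\Delta)]$ be rational activities. Let $S_0\ge2$ be the bit length of these data and let $\eps\in(0,1)$. Then the algorithm returns $\widehat Z$ with $|\widehat Z-Z(G)|\le\eps Z(G)$ in time $(S_0/\eps)^C$.
\end{corollary}

\begin{proof}
Write $d=\Delta-1$ and $\lambda_c=\lambda_c(\Delta)$. We have
\begin{equation}\label{e:lambdac}
e<\Delta\lambda_c=\frac{d+1}{d-1}\Big(1+\frac1{d-1}\Big)^d\le12 .
\end{equation}
Use the equation \eqref{e:hc} with $J_a=[-1,13]$. As $0\le\E u^\infty\le\Delta\lambda_c\le12$, condition \eqref{e:margin} holds. Within distance one of $J_a$ the number $\lambda_ve^{-y}$ has nonnegative real part. There $f_a$ is holomorphic and $|f_a(y)|\le\Delta\lambda_v|e^{-y}|\le12e^2$.

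To verify \eqref{e:contraction}, let $\theta=(1-\delta/5)^{1/2}$. We claim that for all $p_1,\dots,p_d\in[0,1)$ and $x=\lambda_v\prod_i(1-p_i)$,
\begin{equation}\label{e:potential}
\sqrt{\frac x{1+x}}\ \sum_{i=1}^d\sqrt{p_i}\le\theta .
\end{equation}
Let $\bar p$ be the mean of the $p_i$ and let $x_c=\lambda_c(1-\bar p)^d\le4$. Then $\sum_i\sqrt{p_i}\le d\sqrt{\bar p}$ and $x\le(1-\delta)x_c$. On $[0,1]$ the function $p\mapsto(d^2p-1)(1-p)^d$ attains its maximum $1/\lambda_c$ at $p=1/d$. Therefore $d^2\bar p\,x_c\le1+x_c$, and the square of the left side of \eqref{e:potential} is at most
\[
\frac{(1-\delta)\,d^2\bar p\,x_c}{1+(1-\delta)x_c}\le1-\frac{\delta}{1+(1-\delta)x_c}\le\theta^2 .
\]

Given bounded real $u,u'$ and $\tau\in[0,1]$, let $u_k=\Phi^k(u+\tau(u'-u))$. Each $u_k(h)$ is Lipschitz in $\tau$ and has a right derivative $\dot u_k(h)$. For $k\ge1$ put $p_k=1-e^{-u_k/\Delta}$, so that $0\le p_k\le e\lambda_c\le33/\Delta$. The chain rule gives
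\begin{equation}\label{e:chain}
|\dot u_k(h)|\le\1_{\{(\E u_{k-1})(h)\in[-1,13]\}}\ p_k(h)\sum_{b\colon hb\in\cH}|\dot u_{k-1}(hb)| .
\end{equation}
If $k\ge2$ and the indicator equals one, then $p_k(h)=x/(1+x)$ with $x=\lambda_v\prod_b(1-p_{k-1}(hb))$, where $v$ is the head of $a_h$. A history $h\ne o$ has at most $d$ children. Using \eqref{e:potential}, padded with zeros, we obtain by induction on $k\ge1$ that
\[
|\dot u_k(h)|\le\sqrt{33\Delta\,p_k(h)}\ \theta^{k-1}\|u-u'\|\le33\,\theta^{k-1}\|u-u'\|\qquad\text{for }h\ne o .
\]
One more application of \eqref{e:chain} covers $h=o$. Integrating over $\tau$, we see that $\Phi^k$ has Lipschitz constant at most $33^2\theta^{k-2}$ for all $k\ge2$.

The setting of Subsection~\ref{s:setting} thus holds with $B$ depending only on $\delta$. For each of the $n$ choices of the root, Theorem~\ref{t:main} computes $u^\infty(o)/\Delta$ to accuracy $\eps/(4n)$. The sum is within $\eps/4$ of $\log Z(G)$, and we exponentiate it with relative accuracy $\eps/4$.
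\end{proof}

Because the degree is unrestricted, Corollary~\ref{c:hardcore} applies to fine discretizations of continuous models. The reduction in the next proof follows \cite{FGKKP}.

\begin{corollary}[Hard spheres]\label{c:spheres}
Let $d\in\N$ and let $\lambda\in(0,e/\omega_d)$ be rational. For $\ell\in\N$ and $r>0$ let
\[
Z_\ell(r)=\sum_{k\ge0}\frac{\lambda^k}{k!}\operatorname{vol}\big\{x\in([0,\ell)^d)^k\colon|x_i-x_j|\ge r\text{ for all }i\ne j\big\}.
\]
There are $C=C(d,\lambda)$ and a deterministic algorithm which computes $Z_\ell(1)$ to relative accuracy $\eps\in(0,1)$ in time $(2\ell/\eps)^C$.
\end{corollary}

\begin{proof}
Let $g>\sqrt d$ be an integer and let $s=\sqrt d/g$. Let $G$ have vertex set $g^{-1}\mathbb Z^d\cap[0,\ell)^d$, edges between distinct points at distance less than one, and activities $\lambda g^{-d}$. Then $Z(G)$ equals the series for $Z_\ell(1)$ with every $x_i$ rounded down to the grid in the constraints. Rounding changes distances by at most $s$. Hence both $Z(G)$ and $Z_\ell(1)$ lie between $Z_\ell(1+s)$ and $Z_\ell(1-s)$.

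A configuration counted in $Z_\ell(1-s)$ but not in $Z_\ell(1+s)$ has a pair of points at distance in $[1-s,1+s)$. Summing over this pair and dropping its constraints with the other points gives
\[
Z_\ell(1-s)-Z_\ell(1+s)\le\tfrac12\lambda^2\ell^d\omega_d\big((1+s)^d-(1-s)^d\big)Z_\ell(1-s).
\]
For $g=\lceil C_1\ell^d/\eps\rceil$ with $C_1=C_1(d,\lambda)$ large, $Z(G)$ therefore approximates $Z_\ell(1)$ to relative accuracy $\eps/3$.

Comparing volumes, we have $\Delta\le\omega_dg^d(1+s)^d$ for large $C_1$. Fix $\delta>0$ with $\lambda\omega_d<(1-\delta)e$. After enlarging $C_1$ we obtain $\lambda g^{-d}\le(1-\delta)e/\Delta$, which is below $(1-\delta)\lambda_c(\Delta)$ by \eqref{e:lambdac}. Now apply Corollary~\ref{c:hardcore} with accuracy $\eps/3$ to $G$, which has $(g\ell)^d$ vertices.
\end{proof}

Our last application uses the recursion for list colorings of Gamarnik \& Katz \cite{GamarnikKatz}.

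\begin{corollary}[Colorings]\label{c:colorings}
For every $\delta\in(0,1)$ there is a deterministic algorithm which, given a graph $G$ of maximum degree $\Delta\ge1$, an integer $q\ge(3+\delta)\Delta+1$, and $\eps\in(0,1)$, computes the number of proper $q$-colorings of $G$ to relative accuracy $\eps$ in time polynomial in the input length and $\eps^{-1}$.
\end{corollary}

\begin{proof}
If $q\ge n^2/\eps$, then a union bound over the edges shows that $q^n$ is a valid answer. So assume $q<n^2/\eps$.

We first derive the \emph{recursion}. An instance $I$ consists of an induced subgraph $H$ and lists $\mathcal L(v)\subseteq\{1,\dots,q\}$ with $|\mathcal L(v)|\ge\deg_H(v)+q-\Delta$. Let $p_I(v,c)$ be the probability that $v$ has color $c$ in a uniform list coloring of $I$. Let $I_{v,w,c}$ arise by deleting $v$ and removing $c$ from the lists of all neighbors $w'<w$ of $v$. This is again an instance.

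Let $e^{-Y_I(v,c)}$ be the probability that no neighbor of $v$ has color $c$ in a uniform coloring of $I-v$. Conditioning on the neighbors one by one, we get for $c\in\mathcal L(v)$ in the second formula, and for all $c$ in the first,
\begin{equation}\label{e:GK}
\begin{gathered}
Y_I(v,c)=-\sum_{\substack{w\in H,\ w\sim v\\ c\in\mathcal L(w)}}\log\big(1-p_{I_{v,w,c}}(w,c)\big),\\
p_I(v,c)=\frac{e^{-Y_I(v,c)}}{T_I(v)},\qquad T_I(v)=\sum_{c'\in\mathcal L(v)}e^{-Y_I(v,c')}.
\end{gathered}
\end{equation}
The number $T_I(v)$ is the expected number of colors available at $v$, so $q-\Delta\le T_I(v)\le q$. Hence $p_I\le1/(q-\Delta)$ and $0\le Y_I\le\Delta/(q-\Delta-1)\le1/2$.

Fix a greedy proper coloring $\chi$ of $G$. Let $I_i$ be the instance on $\{i,\dots,n\}$ obtained by giving each $j<i$ the color $\chi_j$. The number of colorings of $G$ is $\prod_i1/p_{I_i}(i,\chi_i)$.

Next we \emph{encode} \eqref{e:GK} for a fixed $i$. Let $\beta_0=\frac12\log(1-\Delta/q)$ and choose a rational $\beta\in[\beta_0-\delta/16,\beta_0-\delta/32]$ of bit length $O_\delta(1)$. The types are listed below, where $v\sim w$. The last column gives the value of $u^\infty$ in terms of the instance $I$ reached by the history.
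\[
\begin{array}{l|l|l|l|l}
\text{type}&\text{successors; weight in }P&f(y)&J&u^\infty\\\hline
\mathrm{step}(v,w,c)&\mathrm{sum}(w,c),\ \mathrm{norm}(w);\ \frac12&-\Delta\log(1-\frac{e^{-2y}}q)&[\beta,1]&-\Delta\log(1-p_I(w,c))\\
\mathrm{sum}(v,c)&\text{all }\mathrm{step}(v,\cdot,c);\ \frac1\Delta&y&[-1,1]&Y_I(v,c)\\
\mathrm{free}(v,c)&\text{all }\mathrm{step}(v,\cdot,c);\ \frac1\Delta&e^{-y}&[-1,1]&e^{-Y_I(v,c)}\\
\mathrm{norm}(v)&\text{all }\mathrm{free}(v,\cdot);\ \frac1q&\log y&[\frac12,2]&\log(T_I(v)/q)
\end{array}
\]
The root follows the first row with $(w,c)=(i,\chi_i)$, and it performs the deletions and removals that produce $I_i$. The type $\mathrm{step}(v,w,c)$ performs those in the definition of $I_{v,w,c}$, and the other types perform none. Put $K(a,b)=0$ exactly if $b$ is of the form $\mathrm{step}(\cdot,w,c)$ or $\mathrm{free}(w,c)$, and $a$ deletes $w$ or removes $c$ from its list.

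Then \eqref{e:GK} becomes \eqref{e:fixed}. In the four rows, $\E u^\infty$ lies in $[\beta_0,\frac14]$, $[0,\frac12]$, $[0,\frac12]$, and $[\frac23,1]$, respectively. So \eqref{e:margin} holds for $B\ge32/\delta$.

It remains to prove \emph{contraction}. For $y\ge\beta$ the number $p=e^{-2y}/q$ satisfies
\[
\frac1p-1\ge\big((2+\delta)\Delta+1\big)\Big(1-\frac\delta8\Big)-1\ge\Big(2+\frac\delta2\Big)\Delta .
\]
It follows that all $f_a$ are holomorphic and bounded by an absolute constant within distance $1/10$ of $J_a$. It also follows that in the first row $|f'(y)|=2\Delta p/(1-p)\le\theta$, where $\theta=4/(4+\delta)<1$.

For bounded real $u,u'$ let $e_k$ be the supremum of $|\Phi^k(u)-\Phi^k(u')|$ over the histories which end in a type of the first row. For $k\ge2$ the corresponding supremum is at most $e_{k-1}$ in the second row and at most $3e_{k-1}$ in the third. In the fourth row it is at most $e_{k-2}$, because $y\mapsto\log\sum_{c}e^{-y_c}$ is $1$-Lipschitz in the maximum norm and the projection commutes with the logarithm. Hence
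\[
e_k\le\theta\max\{e_{k-2},e_{k-3}\}\qquad\text{for }k\ge3 .
\]
Since $e_0,e_1,e_2=O(\|u-u'\|)$, the Lipschitz constant of $\Phi^k$ is $O(\theta^{k/3})$. Thus \eqref{e:contraction} holds with $B$ depending only on $\delta$.

Finally, $p_{I_i}(i,\chi_i)=1-e^{-u^\infty(o)/\Delta}\ge e^{-1/2}/q$. Theorem~\ref{t:main} with accuracy $\eps/(32nq)$ therefore yields each of these $n$ probabilities to relative accuracy $\eps/(4n)$. The reciprocal of their product is the required approximation.
\end{proof}

\end{document}
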